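\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Db}{\mathbf{D}^b}
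\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Semistable degenerations and fibrations]{Homological mirror symmetry, semistable degenerations and Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doran, Harder and Thompson proposed that a Tyurin degeneration of a Calabi-Yau manifold is mirror to a Calabi-Yau fibration over $\PP^1$. We prove a categorical form of this correspondence for $K$-trivial semistable K\"ahler degenerations with any number of components and a dual complex of any dimension. The derived category of any homological mirror is fibred in Calabi-Yau categories over a projective base, whose dimension and Hilbert function are those of the dual complex. When monodromy is mirror to a line bundle, that bundle is globally generated and the fibration is a morphism of varieties.
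\end{abstract}
\maketitle

\section{Introduction}

This paper shows that a degeneration of a Calabi-Yau manifold forces its homological mirror to be fibred, and describes the base of the fibration in terms of the degenerate fibre.

Suppose that a Calabi-Yau $d$-fold $V$ has a \emph{Tyurin degeneration}, so that it breaks into two quasi-Fano varieties meeting along an anticanonical divisor. Doran, Harder and Thompson \cite{DHT} predicted that the mirror $W$ is then fibred over $\PP^1$ by Calabi-Yau $(d-1)$-folds, and is glued from two Landau-Ginzburg models. They proved that the glued space has the expected Euler number \cite[Theorem 2.3]{DHT}. They also constructed the fibration, up to flops, when $V$ is a toric hypersurface threefold and the degeneration comes from a nef partition \cite[Corollary 3.5]{DHT}. In general there is no morphism $W\to\PP^1$ \cite[Example 6.1]{DHT}, so their final conjecture asks for a fibration of the category $\Db(W)$ \cite[Conjecture 6.2]{DHT}.

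One would like to know what happens when there are more than two components. This question is raised in \cite[Remark 3.7 and Section 4.3]{DHT}, and Doran and Thompson \cite{DT} later conjectured that every $K$-trivial semistable degeneration is mirror to a fibration.

Our answer, Theorem \ref{thm:main}, is the following. Let $V$ have a $K$-trivial semistable K\"ahler degeneration with $r$ components, whose dual complex $\Sigma$ is a simplicial complex of dimension $m$. Let $W$ be any homological mirror of $V$. Then $\Db(W)$ is linear over a reduced projective scheme $B\subset\PP^{r-1}$ of dimension $m$, in such a way that:
\begin{itemize}
\item $\calO_B(1)$ acts as the monodromy of the degeneration;
\item $B$ has the Hilbert function of the Stanley-Reisner ring of $\Sigma$;
\item the fibre over each smooth point of $B$ is a non-zero Calabi-Yau category of the complementary dimension, and the general fibre is connected.
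\end{itemize}
There is no toric hypothesis, and the degeneration need not be adjacent to a point of maximally unipotent monodromy. The first case, $r=2$, gives the categorical fibration of \cite[Conjecture 6.2]{DHT}. If monodromy is mirror to a line bundle, we obtain a surjective morphism $W\to B$ with connected fibres (Corollary \ref{cor:geometric}).

Earlier work on the correspondence treats elliptic curves \cite{Kan}, lattice polarized K3 surfaces \cite{GT}, periods of toric complete intersections \cite{DKY1,DKY2} and Gross-Siebert mirrors \cite{BD}. A categorical fibration on one family of threefolds was found by Calabrese and Thomas \cite{CT}. The work closest to ours is that of Bai and Haney \cite{BH}, which concerns maximal degenerations ($m=d$). Following a proposal of Perutz and Siebert, they study the Floer cohomology ring of the powers of monodromy and show that it deforms a Stanley-Reisner ring. Assuming that this ring is commutative and that a suitable Lagrangian section exists, they embed perfect complexes on its $\Proj$ into the Fukaya category. Our $B$ is defined by the corresponding ring for arbitrary $m$. For affine log Calabi-Yau varieties, Pomerleano \cite{Pom} obtained an analogous linear structure on the wrapped Fukaya category.

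The main step here is a Floer-theoretic base point free theorem. Monodromy is supported near a tropical hyperplane, which can be translated by a Hamiltonian isotopy. Since $m+1$ general translates have no common point, a Koszul complex built from them is acyclic. The passage from low energy to acyclicity follows Seidel's proof of the Dehn twist exact sequence \cite{Sei2} (see also \cite{WW}), and the covering argument is in the spirit of Varolgunes \cite{Var}.

\medskip

Section \ref{sec:setup} fixes our conventions and lists the results from Floer theory that we use. In Section \ref{sec:monodromy} we construct the translated models of monodromy, and produce one Floer class for each component of the degenerate fibre. In Section \ref{sec:low} we evaluate Floer classes at points of $V$. This yields the properties of the ring and the base point free theorem. The fibration is built in Section \ref{sec:fibrations}. Section \ref{sec:discussion} shows that $K$-triviality is needed and records what is left open.

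\section{Setup and preliminaries}\label{sec:setup}

\subsection{Degenerations}

Calabi-Yau manifolds have dimension $d\ge2$, trivial canonical bundle and $H^i(\calO)=0$ for $0<i<d$. In particular their first Betti number vanishes.

\begin{definition}\label{def:degen}
A \emph{$K$-trivial semistable degeneration} is a proper holomorphic map $t$ from a K\"ahler manifold $(\calV,\omega)$ with trivial canonical bundle to a disc, with the following properties. It is smooth with Calabi-Yau fibres away from $0$. The fibre $X=t^{-1}(0)=X_1\cup\dots\cup X_r$ is a reduced simple normal crossings divisor. Each $X_I=\bigcap_{i\in I}X_i$ is connected or empty.
\end{definition}

The last condition says that the dual complex $\Sigma$ is simplicial. It can always be achieved by a base change and a toroidal modification \cite{KKMS}, which replace monodromy by a power. Put $m=\dim\Sigma$ and
\[\Sigma_k=\Big\{w\in\ZZ_{\ge0}^r:\ \sum_i w_i=k,\ X_{\supp w}\neq\emptyset\Big\}.\]
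Then $|\Sigma_k|$ is the Hilbert function of the Stanley-Reisner ring of $\Sigma$. For $k\geq1$ it is a polynomial of degree $m$, and $|\Sigma_1|=r$.

We write $V$ for a smooth fibre, with the restriction of $\omega$, and $\phi$ for its symplectic monodromy. A grading of $\phi$ is fixed in Lemma \ref{lem:degrees}.

\subsection{Floer theory}\label{sec:floer}

Let $\Lambda$ be the complex Novikov field, with parameter $q$ and valuation ring $\Lambda_0$. We use the Fukaya category of \cite{FOOO1,Fuk,AFOOO}. A \emph{brane} is a closed, embedded, graded, spin Lagrangian submanifold with a bounding cochain of degree one. We need the following facts.

\begin{enumerate}
\item[(F1)] A finite transverse collection of branes defines an $A_\infty$ category over $\Lambda_0$. Up to equivalence over $\Lambda_0$, it is independent of choices and compatible with enlarging the collection \cite[Theorem 1.3 and Sections 13--14]{Fuk}. By construction, the operations $\fm_k$ count polygons with weight $q^{\mathrm{area}}$. So, for distinct branes without triple points, a coefficient of $\fm_k$ has valuation at least the smallest area of a stable holomorphic polygon with the given corners. Equality holds if this area is attained by a single polygon which is regular and rigid.
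\item[(F2)] A Hamiltonian isotopy of Hofer length $\epsilon$ induces an isomorphism of branes over $\Lambda$. The isomorphism, its inverse and the homotopies between their composites and the units have valuation at least $-O(\epsilon)$ \cite[Section 15]{Fuk}.
\item[(F3)] The category is cyclic \cite[Theorem 9.3]{AFOOO}. In particular, Poincar\'e duality holds for morphisms between twisted complexes.
\item[(F4)] There is an $A_\infty$ functor $\Psi$ from branes in $M:=V^-\times V$ to endofunctors of the Fukaya category of $V$. Composition of correspondences is an $A_\infty$ bifunctor over $\Lambda_0$, which $\Psi$ takes to composition of functors \cite[Theorems 1.7, 1.8 and 1.10]{Fuk}. The K\"unneth functor $(L,L')\mapsto L\times L'$ is fully faithful. Up to a fixed shift, $(L,L')\mapsto CF(L\times L',\Gamma)$ is the bimodule of $\Psi(\Gamma)$ \cite[Section 16]{Fuk}.
\end{enumerate}

Let $\calC$ be the split-closed derived Fukaya category of $V$ over $\Lambda$. A \emph{homological mirror} of $V$ is a smooth projective Calabi-Yau $d$-fold $W$ over $\Lambda$, with a $\Lambda$-linear equivalence of enhanced categories $\calC\simeq\Db(W)$. We assume from now on that one exists. Then $\calC$ is non-zero, smooth and proper, with Serre functor $[d]$. Nothing else about $W$ is used before Corollary \ref{cor:geometric}.

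\subsection{Graphs}

For a graded symplectomorphism $\psi$ of $V$, let $\Gamma_\psi\subset M$ be its graph, with the spin structure induced by the volume form of $V$. The diagonal is unobstructed \cite[Theorem 1.9]{FOOO2}, and hence so is every graph. The bounding cochain is unique up to gauge because $H^1(V,\RR)=0$.

Our degree convention is this: if $\psi$ is the time one flow of $-H$, for a small Morse function $H$, then a critical point has degree equal to its Morse index in $CF(\Gamma_\id,\Gamma_\psi)$. With the opposite convention, $\phi$ is replaced by $\phi^{-1}$ throughout.

\begin{lemma}\label{lem:graphs}
Composition with a graph, on either side, is fully faithful over $\Lambda_0$. We have $\Psi(\Gamma_\id)\cong\id_\calC$ and $\Psi(\Gamma_{\psi\chi})\cong\Psi(\Gamma_\psi)\Psi(\Gamma_\chi)$. The functor $\Psi$ is fully faithful on graphs.
\end{lemma}

\begin{proof}
The functors in (F4) are constructed by acting on the constant function $1$ in a tri-module generated by intersection points \cite[Sections 6--8]{Fuk}. When the correspondence is a graph, the source morphism space, the target morphism space and the tri-module have the same generators. Only constant curves have zero energy, so modulo the maximal ideal of $\Lambda_0$ both actions on $1$ are the identity up to sign. Hence composition with $\Gamma_\psi$ and the functor $\Psi(\Gamma_\psi)$ are fully faithful. The formula for $\Psi(\Gamma_{\psi\chi})$ follows from (F4). Thus $E=\Psi(\Gamma_\id)$ is fully faithful with $E^2\cong E$. It is therefore an equivalence, and $E\cong\id$.

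For the last claim we use the argument of automatic generation (compare \cite{Gan}). Products of branes split-generate a subcategory $\mathcal P\simeq\End(\calC)$ of the derived Fukaya category of $M$. It is smooth and proper, hence admissible, and by (F3) it is an orthogonal direct summand. By (F4), $\Psi$ is the projection onto it. A graph has non-zero projection, and it is indecomposable since $\dim HF^0(\Gamma_\psi,\Gamma_\psi)\le1$. So it lies in $\mathcal P$.
\end{proof}

As $c_1(V)=0$, fixed point Floer cohomology $HF^*(\psi)$ is defined by classical transversality \cite{HS}. We will use the following familiar comparison once.

\begin{lemma}\label{lem:compare}
For all $j$ we have $\dim HF^j(\Gamma_\id,\Gamma_\psi)=\dim HF^j(\psi)$.
\end{lemma}

\begin{proof}
We may assume that $\psi$ is non-degenerate. The left side can be computed with a path of almost complex structures \cite{FOOO1}. Choose a generic path $J_\tau$ on $V$ defining $HF^*(\psi)$, and fold it to a path of product structures on $M$. Strips in $M$ unfold to Floer trajectories of $\psi$. A disc or sphere bubble gives a non-constant $J_\tau$-sphere through the point of attachment. Since $c_1=0$, such spheres sweep out a set of codimension at least four, which trajectories of index at most one avoid \cite{HS}. So the moduli spaces that define the differential are the classical regular ones. With our spin structures they carry the classical orientations.

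It remains to remove the bounding cochains. Work modulo $q^E$. On either graph, let $S$ be the set covered by boundaries of discs of area at most $E$. Let $\Theta$ be a compact neighbourhood, disjoint from $S$, of the boundaries of the finitely many rigid strips of area at most $E$. For small Kuranishi perturbations, the operations of positive energy have values supported as close to $S$ as we like. So the bounding cochain is a closed one-form away from $S$. Every cycle in $\Theta$ bounds a real two-chain in $V$, which can be moved off $S$. The bounding cochain is therefore exact on $\Theta$, and vanishes there after a gauge transformation. Hence the two Floer complexes are homotopy equivalent modulo $q^E$ for every $E$, which proves the claim.
\end{proof}

\section{The monodromy of a semistable degeneration}\label{sec:monodromy}

\subsection{A normal form}

Models for symplectic monodromy of the following kind appear in \cite{McL,FP}. We give a proof of the version we need.

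\begin{proposition}\label{prop:normal}
Near $X$ there are a symplectic form cohomologous to $\omega$, neighbourhoods $N_i=\{\mu_i<\epsilon\}$ of the $X_i$, and an $\RR/\ZZ$-valued function $\theta$ defined off $X$, with these properties.
\begin{enumerate}
\item The function $\mu_i\ge0$ vanishes exactly on $X_i$. Its Hamiltonian vector field $\xi_i$ generates a circle action on $N_i$, of weight one on the normal bundle of $X_i$.
\item The $\mu_i$ Poisson commute, and $\xi_i\theta=1$. Thus the Hamiltonian vector field $\nu$ of $\pm\theta$ satisfies $\nu\mu_i=1$ on each $N_i\setminus X$.
\item Let $Y\subset\{0<\min_i\mu_i<\epsilon/2\}$ be a hypersurface that meets each flow line of $\nu$ once, transversally. Then $Y\cap\{\theta=0\}$ is symplectomorphic to $V$, and the return map of the characteristic foliation of $Y$ is Hamiltonian isotopic to $\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
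Write $z_j$ for a local holomorphic equation of $X_j$. We deform $\omega$ and the complex structure through pairs $(\omega,J)$ in which $\omega$ tames $J$ and
\begin{equation}\label{eq:dbar}
\bar\partial_Jz_j/z_j\ \text{ is smooth for all } j.
\end{equation}
Suppose that for each $j<i$ we have a circle action near $X_j$, and that these actions commute and preserve $\omega$, $J$ and all the ideals $(z_l)$ of smooth complex functions. Each choice below is made in a convex set preserved by these actions. By averaging, and cutting off with functions of their moment maps, we make it invariant under the $j$th action near $X_j$ for all $j<i$.

Choose a vector field $E$ near $X_i$ which vanishes on $X_i$, has $J$-linear derivative there, and is such that each $Ez_l/z_l$ is smooth and equals $\delta_{il}$ on $X_i$. Locally, \eqref{eq:dbar} lets us take $E=(\mathrm{Re}\,z_i)e+(\mathrm{Im}\,z_i)Je$ with $\partial_Jz_l(e)=\delta_{il}$. Such a field is the Euler field of a unique germ of tubular neighbourhood \cite{BLM}. Integrating $Ez_l/z_l-\delta_{il}$ along its flow shows that, up to smooth units, $z_i$ is fibrewise linear and the other $z_l$ are fibrewise constant. So rotation of the fibres preserves all the ideals $(z_l)$. It commutes with the earlier actions and preserves $J$ along $X_i$.

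Next we make $J$ invariant. Interpolate between $J$ and its average in a thin neighbourhood of $X_i$, obtaining an endomorphism $A$ that is $C^0$-close to $J$. Replace $J$ by $A(-A^2)^{-1/2}$, which is still tamed. Condition \eqref{eq:dbar} says that $dz_j\circ(J-\sqrt{-1})$ is divisible by $z_j$. This property survives averaging, interpolation and holomorphic functional calculus.

The average $\bar\omega$ of $\omega$ now tames $J$ near $X_i$. If $\rho$ is a Hermitian norm on the tubular neighbourhood, Cartan's formula gives $\bar\omega-\omega=d\beta$ with $\beta=O(\rho)$. Choose a cutoff $h(\rho)$ with small support, equal to $1$ near $0$, for which $\rho h'(\rho)$ is uniformly small. Then
\[\omega+d(h\beta)=(1-h)\omega+h\bar\omega+dh\wedge\beta\]
tames $J$ and is invariant near $X_i$. This completes the induction.

Let $\mu_i$ be the moment map vanishing on $X_i$. It is a positive smooth multiple of $|z_i|^2$. The bracket $\{\mu_i,\mu_j\}$ is locally constant and vanishes on $X_i\cap X_j$, so it is zero. By averaging once more, we add a smooth function to $\arg(t)/2\pi$ to obtain $\theta$ with $\xi_i\theta=1$ near $X_i$. This gives (1) and (2) for small $\epsilon$.

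Let $\kappa$ be non-decreasing, with $\kappa(x)=x$ for $x\le\epsilon/2$ and $\kappa$ constant near $\epsilon$. Extend $\mu_i$ by the constant $\epsilon$ outside $N_i$. Then
\[e^{2\pi\sqrt{-1}\theta}\prod_i\kappa(\mu_i)^{1/2}=te^g\]
for a smooth function $g$. For all the structures $J$ above and all $s\in[0,1]$, the form $\bar\partial_J\log(te^{sg})$ is bounded, whereas $|\partial_J\log(te^{sg})|$ tends to infinity near $X$. So the fibres of $te^{sg}$ over a small circle stay symplectic throughout both deformations. Moser's argument gives (3) for a level set of $|te^g|$, because symplectic isotopies of $V$ are Hamiltonian. Sliding along $\nu$ gives it for every $Y$.
\end{proof}

We take $\epsilon$ so small that $\bigcap_{i\in I}N_i$ is empty if $X_I$ is, and otherwise carries an action of $(\RR/\ZZ)^I$ which is free off $X$. We identify the various copies of $V$ by the flow of $\nu$. This preserves the differences $\mu_i-\mu_l$ between those functions that are close to the minimum. Their differentials on $V$ are linearly independent, for fixed $l$, as the action is free.

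\subsection{Translating the monodromy}

Fix $a\in\RR_{\ge0}^r$ and $\delta>0$, both very small compared with $\epsilon$. Let $y_1,\dots,y_r$ be independent random variables with a common smooth even density, positive exactly on $(-\frac12,\frac12)$. Define the smoothed minimum
\[G(\mu)=\mathbb E\,\min_i\,(\mu_i+a_i+\delta y_i).\]
This function is concave, and its partial derivatives are non-negative with sum $1$. Moreover
\begin{equation}\label{eq:active}
\partial_iG>0\quad\Longleftrightarrow\quad \mu_i+a_i<\mu_l+a_l+\delta\ \text{ for all } l.
\end{equation}
Apply Proposition \ref{prop:normal} to $Y=\{G=c\}$, for a small $c>\max_ia_i$. We find that $\phi$ is represented by the map
\[\phi_G=\exp\Big(\sum_i(\partial_iG)\,\xi_i\Big),\]
which we call a \emph{translate}. All translates commute with one another and preserve the differences $\mu_i-\mu_l$.

\begin{lemma}\label{lem:degrees}
There is a grading of $\phi$ with the following property. Let $\chi$ be a product of translates and their inverses. Near a fixed point, the graded map $\chi$ is the time one flow of a function of the $\mu_i$ which is critical at that point. All fixed points of a small non-degenerate perturbation of $\chi$ have degrees between $0$ and $2d$.
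\end{lemma}

\begin{proof}
Let $\Omega$ trivialize the canonical bundle of $\calV$. Grade the fibres of $\theta|_Y$ by contracting $e^{-2\pi\sqrt{-1}\theta}\Omega$ with the characteristic field. This grades the return map, compatibly with changes of $Y$.

If $\chi=\prod_j\phi_{G_j}^{\pm1}$ fixes $v$, then $n=\sum_j\pm\nabla G_j(v)$ is an integer vector. Near $v$, the map $\chi$ is the time one flow of $\sum_j\pm G_j-n\cdot\mu$. The two gradings differ by the Maslov index of the loop generated by $\sum n_i\xi_i$. This index is zero, because $\xi_i$ acts with weight one both on $\Omega|_{X_i}$ and on $e^{2\pi\sqrt{-1}\theta}$.

Since the $\mu_i$ Poisson commute, the linearized flow at $v$ is unipotent and has mean index zero. The mean index is continuous, and differs from the Conley-Zehnder index by at most $d$ \cite{SZ}. This gives the bound.
\end{proof}

Now take $k$ translates $\phi_1,\dots,\phi_k$, defined by functions $G_j$ with parameters $a_{ij}$ and a common $\delta$. Regard $a_{ij}$ as a label on the edge $(i,j)$ of a complete bipartite graph. Call the translates \emph{general} if the alternating sum of the labels around every cycle has absolute value greater than $2r\delta$. This holds for generic $a_{ij}$ and small $\delta$. A single translate is always general.

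\begin{lemma}\label{lem:fixed}
Let $\phi_1,\dots,\phi_k$ be general and put $\psi=\phi_1\cdots\phi_k$.
\begin{enumerate}
\item If $k=m+1$, every point of $V$ is fixed by some $\phi_j$.
\item The fixed locus of $\psi$ is a disjoint union of compact connected domains $A_w$, indexed by $w\in\Sigma_k$. On $A_w$ each $\nabla G_j$ is a constant basis vector $e_{i_j}$, and $w=\sum_je_{i_j}$.
\item Near $A_w$, the map $\psi$ is the time one flow of $-H_w$, where $H_w\ge0$ vanishes on $A_w$. Choose interior points $v_w\in A_w$. There is a function $f\geq0$, supported near $\bigcup A_w$, with the following property. For small $\eta>0$, replacing each $H_w$ by $H_w+\eta f$ gives a non-degenerate map $\psi_\eta$ whose fixed points of degree zero are exactly the $v_w$. The germ of $f$ at $v_w$ may be any non-degenerate minimum with value zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $v\in V$, consider the graph formed by the edges $(i,j)$ with $\partial_iG_j(v)>0$. By \eqref{eq:active}, a cycle in it would have alternating sum smaller than $r\delta$ in absolute value. So the graph is a forest. At most $m+1$ indices $i$ occur, as $v\in N_i$ for each of them, and hence there are at most $k+m$ edges. If no $\phi_j$ fixes $v$, then each $j$ lies on at least two edges, so $2k\le k+m$. This proves (1).

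The point $v$ is fixed by $\psi$ exactly when $w=\sum_j\nabla G_j(v)$ is integral, and then $w\in\Sigma_k$. In that case the edge weights $\partial_iG_j(v)$ have integer sum at every vertex of a forest. Removing leaves shows that they are integers, so each $\nabla G_j(v)$ is a basis vector.

Conversely, let $w\in\Sigma_k$ have support $I$. The set $Q_w\subset\RR^r$ on which $\sum_j\nabla G_j=w$ is convex, by concavity. It is non-empty: take $\mu_l$ large for $l\notin I$, and maximize $\sum_jG_j-w\cdot\mu$ over $\RR^I/\RR(1,\dots,1)$. The indices $i_j$ are therefore constant on $Q_w$, and $Q_w$ is given by
\begin{equation}\label{eq:Q}
\mu_l+a_{lj}\ \ge\ \mu_{i_j}+a_{i_jj}+\delta\qquad(1\le j\le k,\ l\ne i_j).
\end{equation}
The same argument with $2\delta$ in place of $\delta$ shows that $Q_w$ has an interior point.

Realize $V$ inside $\{\sum_jG_j=kc\}$, with $c$ much larger than $\delta$ and the $a_{ij}$. The preimage $A_w$ of $Q_w$ is then cut out by three conditions: $\theta=0$; the vector $(\mu_i)_{i\in I}$ lies in a compact convex set of positive vectors; and each other $\mu_l$ is at least a positive continuous function of this vector. A level set of $(\mu_i)_{i\in I}$ is a torus bundle over the connected manifold $X_I$. The third condition removes tubular neighbourhoods of transverse submanifolds of codimension two. The first cuts each torus in a connected set. So $A_w$ is non-empty and connected, proving (2).

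For (3), put $H_w=\sum_j(\mu_{i_j}+a_{i_jj}-G_j)$, so that
\[dH_w=-\sum_{j,l}(\partial_lG_j)\,d(\mu_l-\mu_{i_j}).\]
Since $Q_w$ has an interior point, a partition of unity gives a vector field $\zeta$ near $\partial A_w$ with $\zeta(\mu_l-\mu_{i_j})<0$ wherever equality holds in \eqref{eq:Q}. It points out of $A_w$, and $\zeta H_w\ge0$ near $\partial A_w$. As $A_w$ is connected, it carries a Morse function $f$ with $\zeta f>0$ near the boundary and with a single local minimum, of the prescribed form, at $v_w$. On a thin neighbourhood of $A_w$, the function $H_w+\eta f$ is $C^2$-small and has the same critical points as $f$. These are the fixed points of $\psi_\eta$ there, and their degrees are their Morse indices by Lemma \ref{lem:degrees}. Cut $f$ off further out. For small $\eta$ there are no other fixed points, by compactness.
\end{proof}

We call $\psi_\eta$ a \emph{Morse model} of $\psi$.

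\subsection{One class for each component}

The next result uses the total space of the degeneration. The count of planes is a variant of Seidel's count of sections \cite{Sei2} and of the log PSS map \cite{GP,BH}.

\begin{proposition}\label{prop:planes}
We have $\dim HF^0(\Gamma_\id,\Gamma_\phi)=r$.
\end{proposition}

\begin{proof}
Take a translate with $a=0$. For each $i$, choose an equivariant Darboux chart $D_i\times\{|z|<\mathrm{const}\}$ at a point $v_i\in X_i$ far from the other components, where $D_i\subset\CC^d$ is a ball centred at $v_i$. We may assume that $\theta$ is the standard angle in this chart. Then $D_i$ is identified with a ball in $A_{e_i}$. Choose a Morse model $\phi_\eta$ with $f=|v-v_i|^2/2$ on $D_i$. Its Floer complex has basis $v_1,\dots,v_r$ in degree zero and vanishes in negative degrees. By Lemma \ref{lem:compare}, it is enough to find $r$ independent cocycles of degree zero in the classical complex.

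For small $c>0$, the domain $\calV_c=\{G\le c\}$ contains $X$ in its interior. The flow of $\nu$ identifies its boundary with a fixed copy $(Y,\omega_Y)$ of the mapping torus. Attach the end $[0,\infty)\times Y$, with coordinate $s$. The resulting manifold contains $D_i\times\CC$. Extend $f$ to $Y$ invariantly under $\xi_i$ near $A_{e_i}$. Let $b(s)$ increase from $0$ for $s\le2$ to $1$ for $s\ge3$, and give the end the form $\omega_Y+d(b\eta f\,d\theta)$.

On the end, use an almost complex structure whose holomorphic sections over $[0,\infty)\times\RR/\ZZ$ solve Floer's equation for this form. Choose it independent of $c$, and translation invariant for $s\geq3$. Extend it compatibly over $\calV_c$. We take it standard in the $D_i$ directions, and a product on $D_i\times\CC$ where $b=0$.

Consider holomorphic planes $u$ asymptotic to a fixed point of $\phi_\eta$. On the end, $u$ is a section. Its energy $E(u)$, the integral of the two-forms above, is a homotopy invariant. It equals the area of $u$ in $\calV_c$ plus the integral over the end of $|\partial_su|^2+b'\eta f$. All these terms are non-negative. The plane $u_i=\{v_i\}\times\CC$ has energy $c$.

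We claim that, for small $c$, it is the only plane asymptotic to $v_i$ with $E(u)\le2c$. By Floer compactness on the end, such a plane is uniformly close to $u_i$ where $s\ge1$. On the remaining part its projection to $D_i$ is holomorphic wherever it is defined, so monotonicity keeps it inside $D_i\times\CC$. Hence $E(u)=c$, and the formula for the energy forces $u=u_i$. The same estimates exclude broken and nodal curves of this energy. The plane $u_i$ is regular and rigid: its linearized operator is conjugate to $\bar\partial$ on maps $\CC\to\CC^d$ with a small exponential decay in $s$, which is bijective. These conclusions persist under small perturbations, so we may take the almost complex structure generic.

Since $\Omega$ defines the grading, planes asymptotic to a fixed point $\gamma$ have index $\deg\gamma$ in every homotopy class. They are somewhere injective, hence regular. As $c_1=0$, holomorphic spheres sweep out a set of codimension at least four, which planes and trajectories of index at most one avoid. So the usual compactness and gluing arguments \cite{HS,BEHWZ} show that
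\[x_i=\sum_u\pm\,q^{E(u)}\gamma_u\]
is a cocycle. Here $u$ runs over the rigid planes with intersection numbers $u\cdot X_l=\delta_{il}$, and $\gamma_u$ is the limit of $u$. These intersection numbers are constant in families and under breaking, because $X_l$ is compact. By the claim, $x_i=\pm q^cv_i$ modulo $q^{2c}$. So the $x_i$ are independent.
\end{proof}

\section{Floer theory at low energy}\label{sec:low}

Put $\Phi=\Psi(\Gamma_\phi)$, the monodromy autoequivalence of $\calC$, and
\[R=\bigoplus_{k\ge0}R_k,\qquad R_k=\Hom^0(\id_\calC,\Phi^k)=HF^0(\Gamma_\id,\Gamma_{\phi^k}).\]
The product of $a\in R_k$ and $b\in R_l$ is $a\cdot b=(a\Phi^l)\circ b=(\Phi^kb)\circ a$. Lemmas \ref{lem:graphs} and \ref{lem:degrees} give
\begin{equation}\label{eq:negative}
R_0=\Lambda,\qquad \Hom^{j}(\Phi^k,\Phi^l)=0\quad\text{for } j<0 \text{ and } k,l\in\ZZ.
\end{equation}
We will study $R$ by treating its elements as sections of line bundles, which can be evaluated at points.

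\subsection{Evaluation at points}

Fix finitely many graphs of products of translates. A \emph{test brane} $T$ is a Hamiltonian deformation of some $\Gamma_{\phi^l}$ which is transverse to all of them, and such that any two of them that pass through a point of $T$ coincide near that point. A generic deformation has these properties. We use finitely many test branes, meeting the graphs in disjoint finite sets. At each such point $p$, fix a Darboux chart $(x,y)$ of $M$ in which the graphs through $p$ are $\{y=0\}$ and $T$ is $\{x=0\}$. Fix an almost complex structure on $M$ which is standard in these charts.

Our graphs are not transverse to each other, so we must perturb them. A \emph{perturbation} of $\Gamma$ is a sequence $\Gamma^{(n)}$ of Hamiltonian deformations whose Hamiltonians tend to $0$ in $C^\infty$. Each argument involves finitely many perturbations, which we put in general position for each $n$.

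To neglect energies that tend to zero, fix a non-principal ultrafilter on the indices $n$. Let ${}^*\Lambda$ be the ultrapower of $\Lambda$, and define the valuation of a sequence to be the limit of its valuations along the ultrafilter. The elements of non-negative valuation form a valuation ring $\fo$, with fraction field ${}^*\Lambda$. Its maximal ideal $\fn$ consists of the elements of positive valuation. The residue field $\fo/\fn$ is infinite. A statement of finite-dimensional linear algebra holds over ${}^*\Lambda$ exactly when it holds for almost all $n$.

Sequences of Floer cochains of non-negative valuation form an $A_\infty$ category over $\fo$. We write $CF_\fo$ for its morphism complexes. By (F2), any two perturbations of the same graph are isomorphic in this category, so we omit them from the notation. Put $\calH(\Gamma,\Gamma')=H^0CF_\fo(\Gamma,\Gamma')$. Note that $CF_\fo(T,\Gamma)$ is free on the finite set $T\cap\Gamma$.

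\begin{lemma}\label{lem:small}
Consider a sequence of stable polygons with one side on $T$ and the others on perturbations of graphs, whose areas tend to zero. Along a subsequence, their images converge to a connected set, each point of which lies on the limiting Lagrangians of at least two sides. The side on $T$ converges to a single point.
\end{lemma}

\begin{proof}
Pass to a Hausdorff limit, which is connected. Suppose it contains a point that lies on at most one of the limiting Lagrangians. A fixed ball around this point contains no corners and meets at most one boundary condition. The polygons run from near its centre to its boundary, so monotonicity bounds their areas from below. This is a contradiction. The limit of the side on $T$ is then a connected subset of a finite set.
\end{proof}

By (F1) and this lemma, every operation $\fm_k(u_{k-1},\dots,u_1,-)$ from $CF_\fo(T,\Gamma)$ to $CF_\fo(T,\Gamma')$ is diagonal modulo $\fn$. That is, it sends $p$ to a multiple of $p$, and to zero if $p\notin\Gamma'$. In particular the differential of $CF_\fo(T,\Gamma)$ vanishes modulo $\fn$, since it raises degree.

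For $p\in T\cap\Gamma\cap\Gamma'$, we obtain an $\fo$-linear map
\[\ev_p\colon\calH(\Gamma,\Gamma')\longrightarrow\fo/\fn\]
by taking the scalar by which a class acts on $p$. These maps are multiplicative under composition. So isomorphisms have non-zero values, and a change of perturbations multiplies $\ev_p$ by a non-zero constant. We say that $p=(v,v')\in M$ \emph{lies over} $v$.

\begin{lemma}\label{lem:ev}
Let $\psi$ be a product of $k$ general translates and $\chi$ any product of translates. Then $\calH(\Gamma_\chi,\Gamma_{\psi\chi})$ embeds in $\fo^{\Sigma_k}$. If $\dim R_k=|\Sigma_k|$, it has a basis $(b_w)_{w\in\Sigma_k}$ such that $\ev_p(b_w)\ne0$ exactly when $p$ lies over $A_w$.
\end{lemma}

\begin{proof}
The intersection $\Gamma_\chi\cap\Gamma_{\psi\chi}$ is the part of $\Gamma_\chi$ lying over $\bigcup A_w$. Compute with the pair $(\Gamma_\chi,\Gamma_{\psi_\eta\chi})$, where $\psi_\eta$ is a Morse model and $\eta=\eta_n\to0$. There are no generators of negative degree, and there is one generator $b_w$ of degree zero over each $A_w$. This gives the embedding. If $\dim R_k=|\Sigma_k|$, then in every Morse model all the $b_w$ are cocycles.

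Suppose that $p$ lies over $A_{w'}$ with $w'\neq w$. The union of the pairwise intersections of $T$, $\Gamma_\chi$ and $\Gamma_{\psi\chi}$ has $p$ and $b_w$ in different connected components. So $\ev_p(b_w)=0$ by Lemma \ref{lem:small}.

It remains to show that $\ev_p\ne0$. For this we may use a Morse model adapted to $p$. Choose $f$ to be $|x|^2/2$ in the chart at $p$. The perturbed graph is then $\{y=\pm dF\}$, with $F/\eta\to|x|^2/2$. A further modification, which creates no intersection points, makes it equal to
\[\{y=\pm\eta(x-x_0)\},\qquad x_0=(\eta,\dots,\eta),\]
on a fixed ball. Our three Lagrangians are now products of lines in $\CC^{2d}$. In each factor the lines bound one triangle, of area $\eta^3/2$. It has the orientation required for $\fm_2$, because the corner at $x_0$ has degree zero. By the argument principle, the product of the Riemann maps is the only polygon in the ball with the given corners. It is regular, as its linearization is a sum of rank one operators of index zero.

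A polygon that leaves the ball crosses a shell in which the three Lagrangians are at distance at least $C\eta$ from each other. By monotonicity it has area at least $C'\eta^2$, which exceeds $d\eta^3$ for large $n$. Being the only polygon below a given area, and being regular, are preserved by a sufficiently small move into general position. So by (F1) the coefficient defining $\ev_p$ has valuation tending to zero, and is a unit of $\fo$.
\end{proof}

\subsection{The ring of the degeneration}

\begin{proposition}\label{prop:ring}
The ring $R$ is commutative, reduced and generated by $R_1$, and $\dim R_k=|\Sigma_k|$. Moreover $\Phi a=a\Phi$ for all $a\in R$.
\end{proposition}

\begin{proof}
Let $\psi=\phi_1\cdots\phi_k$ be a product of general translates. Choose a test brane which meets the diagonal at a point $p_w$ over each $A_w$. A small deformation of the diagonal will do. By Proposition \ref{prop:planes}, Lemma \ref{lem:ev} provides a basis for each step of the chain
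\[\Gamma_\id\longrightarrow\Gamma_{\phi_1}\longrightarrow\Gamma_{\phi_2\phi_1}\longrightarrow\dots\longrightarrow\Gamma_\psi.\]
Given $w\in\Sigma_k$ with indices $i_1,\dots,i_k$ as in Lemma \ref{lem:fixed}, take the $i_j$th basis element at the $j$th step and compose. The result has non-zero value at $p_w$, and value zero at $p_{w'}$ for $w'\ne w$. These $|\Sigma_k|$ composites are therefore linearly independent. Lemma \ref{lem:ev} gives $\dim R_k\le|\Sigma_k|$. So equality holds, and $R_k$ is spanned by products of elements of $R_1$.

Now put $\calH=\calH(\Gamma_\id,\Gamma_\psi)$, which is an $\fo$-lattice in $R_k\otimes{}^*\Lambda$. By Lemma \ref{lem:graphs}, the map $a\mapsto a\Phi^k$ identifies it with $\calH(\Gamma_\psi,\Gamma_{\psi^2})$. Evaluation at $p_w$ on these two modules gives functionals $\ev_w$ and $\ev_w'$ on $\calH/\fn\calH$. By Lemma \ref{lem:ev}, each of the two families is a basis of the dual space. For $a,b\in\calH$ we have
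\begin{equation}\label{eq:product}
\ev_{p_w}(a\cdot b)=\ev'_w(a)\ev_w(b).
\end{equation}
Any non-zero element of $R_k\otimes{}^*\Lambda$ has a multiple in $\calH\setminus\fn\calH$.

Take $k=1$, and $u\in\calH$ with all $\ev_w(u)\ne0$. By \eqref{eq:product}, the map $a\mapsto a\cdot u$ is injective on $R_1\otimes{}^*\Lambda$. So $a\mapsto a\cdot u$ is injective on $R_1$ for $u$ in a dense open subset of $R_1$. Define a linear automorphism $\sigma$ of $R_1$ by $\Phi u=\sigma(u)\Phi$. The two formulas for the product give $u\cdot u'=\sigma(u')\cdot u$. Hence $(\sigma(u)-u)\cdot u=0$ for all $u$, and so $\sigma=\id$. As $R_1$ generates, $R$ is commutative and $\Phi a=a\Phi$ for all $a$.

Return to arbitrary $k$. Commutativity and \eqref{eq:product} show that $\ev'_w$ is a non-zero multiple of $\ev_w$. So \eqref{eq:product} gives $a^2\ne0$ for every non-zero $a\in R_k$. Thus $R$ is reduced.
\end{proof}

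\subsection{A base point free theorem}

By \eqref{eq:negative}, a bounded complex whose terms are sums of powers of $\Phi$ has a totalization in $\End(\calC)$, which is unique up to isomorphism.

\begin{proposition}\label{prop:koszul}
There are $u_0,\dots,u_m\in R_1$ whose Koszul complex
\[\id_\calC\longrightarrow\Phi^{\oplus(m+1)}\longrightarrow(\Phi^2)^{\oplus\binom{m+1}{2}}\longrightarrow\dots\longrightarrow\Phi^{m+1}\]
has zero totalization.
\end{proposition}

\begin{proof}
Choose general translates $\phi_0,\dots,\phi_m$. For $S\subset\{0,\dots,m\}$, let $\Gamma_S$ be the graph of $\prod_{j\in S}\phi_j$. Choose test branes $T_l\cong\Gamma_{\phi^l}$ for $0\le l\le m+1$.

For $j\notin S$, composing on the left and right with the other factors gives an isomorphism
\[\calH(\Gamma_\id,\Gamma_{\phi_j})\longrightarrow\calH(\Gamma_S,\Gamma_{S\cup\{j\}}),\qquad u\longmapsto u^S,\]
by Lemma \ref{lem:graphs}. For $p\in T_l\cap\Gamma_S\cap\Gamma_{S\cup\{j\}}$, the functional $u\mapsto\ev_p(u^S)$ is non-zero by Lemma \ref{lem:ev}. There are finitely many of these functionals and $\fo/\fn$ is infinite. So we can choose $u_j$ on which none of them vanishes.

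The classes $u_j^S$ form a commutative cube. By Lemma \ref{lem:degrees}, the Floer complexes between its vertices vanish in negative degrees. So the squares commute at the level of cochains, and all higher products of the edges vanish. With the Koszul signs, the cube is a twisted complex $K$.

The complex $CF_\fo(T_l,K)$ is finite and free over $\fo$. Modulo $\fn$ it is a direct sum of complexes $K_p$, one for each point $p$ of $T_l\cap\bigcup_S\Gamma_S$, where $K_p$ has one generator for each $S$ with $p\in\Gamma_S$. Suppose $p$ lies over $v$. By Lemma \ref{lem:fixed}(1), some $\phi_j$ fixes $v$. As translates commute, for $j\notin S$ we have $p\in\Gamma_S$ if and only if $p\in\Gamma_{S\cup\{j\}}$. Filter $K_p$ by the size of $S\setminus\{j\}$. The associated graded is a sum of two-term complexes with differentials $\pm\ev_p(u_j^S)\neq0$. Hence $K_p$ is acyclic.

By Nakayama's lemma, $CF_\fo(T_l,K)$ is acyclic. So for almost all $n$ the twisted complex $K^{(n)}$ over $\Lambda$ is orthogonal to every $T_l$. It is then orthogonal to its own terms, and so it is zero. Fix one such $n$ and apply $\Psi$. Isomorphisms $\Psi(\Gamma_{\phi_j}^{(n)})\cong\Phi$ turn the $u_j$ into elements of $R_1$, and the cube into their Koszul complex.
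\end{proof}

\section{Fibrations on the mirror}\label{sec:fibrations}

\subsection{Categorical fibrations}

Let $B=\Proj R$. By Proposition \ref{prop:ring}, it is a reduced subscheme of $\PP^{r-1}$ of dimension $m$, with homogeneous coordinate ring $R$.

We regard $\calC$ as a $\Lambda$-linear stable $\infty$-category. A \emph{$B$-linear structure} on $\calC$ is an exact $\Lambda$-linear monoidal functor $\Perf(B)\to\End(\calC)$; see \cite{Per}. Its \emph{fibre} over a closed point $b$ is
\[\calC_b=\calC\otimes_{\Perf(B)}\Perf(b).\]
Objects $A,A'$ of a $B$-linear category have a quasi-coherent complex of morphisms $\sHom(A,A')$, characterized by
\[R\Gamma(B,\sHom(A,A')\otimes F)=\Hom(A,F\cdot A')\qquad\text{for }F\in\Perf(B).\]
Its derived fibre at $b$ is the complex of morphisms between the images of $A$ and $A'$ in the fibre category. If the category is proper over $\Lambda$, then $\sHom(A,A')$ is bounded and coherent. Indeed, all twists of its pushforward to projective space have finite-dimensional total cohomology, so Beilinson's resolution applies.

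\begin{proposition}\label{prop:action}
There is a $B$-linear structure on $\calC$ in which $\calO_B(1)$ acts as $\Phi$. A $B$-linear endofunctor of $\calC$ that is isomorphic to the identity over $\Lambda$ is isomorphic to it over $B$.
\end{proposition}

\begin{proof}
Let $\calB\subset\End(\calC)$ be the full subcategory of finite sums of powers of $\Phi$. By \eqref{eq:negative} its mapping spaces are discrete. It is therefore an ordinary monoidal category, and no higher coherences need to be checked in it. Let $\calG$ be the category of finitely generated graded free $R$-modules. The assignments $R(k)\mapsto\Phi^k$ and $a\mapsto a\Phi^k$ define a functor $\calG\to\calB$. It is monoidal because $\Phi a=a\Phi$.

The category of graded perfect $R$-complexes is the stable envelope of $\calG$. So, by its universal property, it acts on $\calC$. An action descends to the idempotent completed quotient by any tensor ideal that acts as zero; for these formal properties see \cite[Sections 4.1.7 and 4.8.1]{Lur}.

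First restrict the action along the map $\Lambda[x_0,\dots,x_m]\to R$ with $x_j\mapsto u_j$. The twists of the Koszul complex act as zero, by Proposition \ref{prop:koszul}. So $\Perf(\PP^m)$ acts on $\calC$, and by composition on the proper category $\End(\calC)$. The complex $\sHom(\id,\id)$ on $\PP^m$ is bounded and coherent, and $R_k$ is the zeroth cohomology of its $k$th twist. Hence $R$ is a finite module over $\Lambda[x_0,\dots,x_m]$, and the $u_j$ have no common zero on $B$.

It follows that the twists of the Koszul complex over $R$ split-generate the graded perfect complexes supported at the irrelevant ideal. The idempotent completed quotient by these is $\Perf(B)$ \cite{Nee}. This gives the $B$-linear structure.

A $B$-linear structure on the identity functor is a monoidal automorphism of the action $\Perf(B)\to\End(\calC)$ \cite[Section 4.7.1]{Lur}. By the universal properties just used, this is the same as a monoidal automorphism of $\calG\to\calB$. Such an automorphism is determined by the scalar by which it acts on $\Phi$. Naturality with respect to a non-zero element of $R_1$ forces this scalar to be $1$.
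\end{proof}

We call a category \emph{connected} if it is not an orthogonal sum of two non-zero subcategories.

\begin{proposition}\label{prop:fibres}
Every fibre $\calC_b$ is non-zero. If $b$ is a smooth point of $B$, then $\calC_b$ is proper with Serre functor $[d-\dim_bB]$. For $b$ in a dense open subset of $B$, the fibre is connected.
\end{proposition}

\begin{proof}
Suppose that $\calC_b=0$, and let $A$ be a generator of $\calC$. Then $\sHom(A,A)$ vanishes on a neighbourhood $\{g\ne0\}$ of $b$, for some $g\in R_k$. So the colimit of $\id\to\Phi^k\to\Phi^{2k}\to\cdots$ along $g$ is zero. Since $\calC$ is smooth, $\id$ is a compact bimodule, and hence $g$ is nilpotent. This contradicts $g(b)\neq0$.

Let $\omega_B^\bullet$ be the dualizing complex. The $B$-linear bimodule
\[(A',A)\longmapsto R\mathcal{H}om_B(\sHom(A,A'),\omega_B^\bullet)\]
has the form $\sHom(A',\mathsf SA)$ for a $B$-linear functor $\mathsf S\colon\calC\to\mathrm{Ind}\,\calC$. By Grothendieck duality, its global sections are dual to $\Hom(A,A')$. So over $\Lambda$ the functor $\mathsf S$ is the Serre functor $[d]$ of $\calC$. By Proposition \ref{prop:action}, $\mathsf S\cong[d]$ over $B$. Near a smooth point $b$, the complex $\sHom(A,A')$ is perfect and $\omega_B^\bullet\cong\calO_B[\dim_bB]$. Restricting the isomorphism of bimodules to $b$ shows that $\calC_b$ has Serre functor $[d-\dim_bB]$.

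Finally, let $\mathcal E=\sHom(\id,\id)$, now formed on $B$. Taking large twists in \eqref{eq:negative} and in the definition of $R$, we see that $\mathcal E$ has no cohomology sheaves in negative degrees, and that its zeroth cohomology sheaf is $\calO_B$. As $B$ is reduced, it has a dense smooth open subset on which all the cohomology sheaves of $\mathcal E$ are locally free. For $b$ in this subset, let $i^*\colon\calC\to\calC_b$ be the restriction and $i_*$ its right adjoint. Then $i_*i^*$ is the action of $\calO_b$, so
\[\Hom^0(\id,i_*i^*)=H^0(\mathcal E\otimes\calO_b)=\Lambda.\]
The image of $i^*$ split-generates $\calC_b$. An orthogonal decomposition of $\calC_b$ would therefore split $i_*i^*$ into two summands, each receiving a non-zero map from $\id$. So $\calC_b$ is connected.
\end{proof}

Propositions \ref{prop:ring}, \ref{prop:action} and \ref{prop:fibres} together give our main result.

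\begin{theorem}\label{thm:main}
Let $V$ be a Calabi-Yau $d$-fold with a $K$-trivial semistable degeneration as in Definition \ref{def:degen}, having $r$ components and dual complex $\Sigma$ of dimension $m$. Let $W$ be a homological mirror of $V$. Then $\Db(W)$ is linear over a reduced projective scheme $B\subset\PP^{r-1}$ of dimension $m$, and the following hold.
\begin{enumerate}
\item The bundle $\calO_B(1)$ acts as the monodromy autoequivalence $\Phi$.
\item The homogeneous coordinate ring of $B$ is $\bigoplus_{k\geq0}\Hom^0(\id,\Phi^k)$, and it has dimension $|\Sigma_k|$ in degree $k$.
\item All fibres are non-zero, and the general fibre is connected.
\item The fibre over each smooth point $b$ is a Calabi-Yau category of dimension $d-\dim_bB$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:simplex}
If all $r$ components have a common point, then $\Db(W)$ is linear over $\PP^{r-1}$, and every fibre is a non-zero Calabi-Yau category of dimension $d-r+1$.
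\end{corollary}

\begin{proof}
Here $m=r-1$, so $B=\PP^{r-1}$.
\end{proof}

This covers semistable degenerations of the shape suggested in \cite[Remark 3.7]{DHT}, in which one equation factors into several. A Tyurin degeneration $X_1\cup_ZX_2$ is $K$-trivial because $Z$ is anticanonical, and $Z$ is connected because $H^1(X_i,\omega_{X_i})=0$. So the case $r=2$ gives \cite[Conjecture 6.2]{DHT} whenever the symplectic form comes from a K\"ahler form on the total space.

\begin{remark}\label{rem:glue}
The $r$ standard charts of $\PP^{r-1}$ cover $B$. By Zariski descent, $\Db(W)$ is glued from its restrictions to them, so it has as many pieces as $X$ has components. For $r=2$ these are two Calabi-Yau fibrations over affine lines, glued over the punctured line. This is a categorical counterpart of the gluing in \cite[Theorem 2.3]{DHT}, in which the glued object is equivalent to the Fukaya category of $V$.
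\end{remark}

\subsection{Fibrations by varieties}

For degenerations adjacent to the large complex structure limit that defines $W$, one expects $\Phi$ to be the tensor product with a line bundle (compare \cite[Section 5.1]{DHT}). In that case the fibration is geometric, with no appeal to the abundance conjecture.

\begin{corollary}\label{cor:geometric}
In Theorem \ref{thm:main}, suppose that $\Phi\cong-\otimes\calL$ for a line bundle $\calL$ on $W$. Then $\calL$ is globally generated and $h^0(W,\calL^k)=|\Sigma_k|$ for all $k\ge0$. The system $|\calL|$ defines a surjective morphism $\pi\colon W\to B$ with connected fibres, and $B$ is a projectively normal variety of dimension $m$. The general fibre is smooth of dimension $d-m$, with trivial canonical bundle.
\end{corollary}

\begin{proof}
The kernel of $\Phi^k$ is the sheaf $\calL^k$ on the diagonal, so $R$ is the section ring of $\calL$. By Proposition \ref{prop:koszul}, the Koszul complex of the sections $u_0,\dots,u_m$ is exact. So they have no common zero. The morphism to $\Proj$ of the section ring of a globally generated bundle is surjective and satisfies $\pi_*\calO_W=\calO_B$. The section ring is a normal domain, and it is generated in degree one by Proposition \ref{prop:ring}. The last statement follows from generic smoothness and adjunction.
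\end{proof}

\begin{example}
Keep the hypotheses of Corollary \ref{cor:geometric}. If $X$ is a chain of $r\ge2$ components, as in \cite[Section 4.3]{DHT}, then $|\Sigma_k|=(r-1)k+1$. So $B$ is a rational normal curve, $W$ is fibred over $\PP^1$, and $\calL=\pi^*\calO_{\PP^1}(r-1)$.

If $d=3$ and $\Sigma$ is the boundary of a $4$-simplex, as for the degeneration of the quintic to five hyperplanes, then $B$ is a quintic hypersurface in $\PP^4$ and $\pi$ is birational. This agrees with the usual singular model $(y_0+\dots+y_4)^5=\lambda\,y_0\cdots y_4$ of the mirror quintic.
\end{example}

\section{Limitations}\label{sec:discussion}

The hypothesis of $K$-triviality cannot be dropped. Suppose that $d\ge3$ and that $V$ acquires one node. A base change of order two and a blow-up give a semistable degeneration which is not $K$-trivial. Its monodromy is the square of the Dehn twist in the vanishing sphere $L$. With the grading that is trivial away from $L$, we have $\Phi L\cong L[\pm(2d-2)]$ \cite{Sei1}, and $HF^*(L,L)\ne0$. So $\Hom^*(L,\Phi^kL)$ occupies unbounded degrees as $k$ grows. If $\Phi$ were the action of $\calO_B(1)$ for a projective scheme $B$, these groups would be the cohomology of the twists of one bounded complex. Hence no such $B$ exists.

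Theorem \ref{thm:main} does not prove homological mirror symmetry. Like \cite[Conjecture 6.2]{DHT}, it takes a homological mirror as given, here for the Fukaya category of Section \ref{sec:floer}. We have not identified the general fibre with a Fukaya category of a minimal stratum of $X$, nor the pieces in Remark \ref{rem:glue} with independently constructed Landau-Ginzburg models of the $X_i$. Outside the situations of Corollaries \ref{cor:simplex} and \ref{cor:geometric}, we have also not shown that $B$ is irreducible.

\begin{thebibliography}{BEHWZ}

\bibitem[AFOOO]{AFOOO} M. Abouzaid, K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem[BH]{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.

\bibitem[BD]{BD} L. J. Barrott and C. F. Doran, \emph{Towards the Doran-Harder-Thompson conjecture via the Gross-Siebert program}, arXiv:2105.02617.

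\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. 7 (2003).

\bibitem[BLM]{BLM} H. Bursztyn, H. Lima and E. Meinrenken, \emph{Splitting theorems for Poisson and related structures}, J. Reine Angew. Math. 754 (2019).

\bibitem[CT]{CT} J. Calabrese and R. P. Thomas, \emph{Derived equivalent Calabi-Yau threefolds from cubic fourfolds}, Math. Ann. 365 (2016).

\bibitem[DHT]{DHT} C. F. Doran, A. Harder and A. Thompson, \emph{Mirror symmetry, Tyurin degenerations and fibrations on Calabi-Yau manifolds}, arXiv:1601.08110.

\bibitem[DKY1]{DKY1} C. F. Doran, J. Kostiuk and F. You, \emph{The Doran-Harder-Thompson conjecture for toric complete intersections}, arXiv:1910.11955.

\bibitem[DKY2]{DKY2} C. F. Doran, J. Kostiuk and F. You, \emph{Degenerations, fibrations and higher rank Landau-Ginzburg models}, arXiv:2112.12891.

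\bibitem[DT]{DT} C. F. Doran and A. Thompson, \emph{The mirror Clemens-Schmid sequence}, arXiv:2109.04849.

\bibitem[FP]{FP} J. Fern\'andez de Bobadilla and T. Pe{\l}ka, \emph{Fibrations by Lagrangian tori for maximal Calabi-Yau degenerations and beyond}, arXiv:2312.13248.

\bibitem[Fuk]{Fuk} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025), 031.

\bibitem[FOOO1]{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem[FOOO2]{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Antisymplectic involution and Floer cohomology}, Geom. Topol. 21 (2017).

\bibitem[Gan]{Gan} S. Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[GP]{GP} S. Ganatra and D. Pomerleano, \emph{A log PSS morphism with applications to Lagrangian embeddings}, J. Topol. 14 (2021).

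\bibitem[GT]{GT} L. Giovenzana and A. Thompson, \emph{Degenerations and fibrations of K3 surfaces: lattice polarisations and mirror symmetry}, arXiv:2405.12009.

\bibitem[HS]{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Kan]{Kan} A. Kanazawa, \emph{Doran-Harder-Thompson conjecture via SYZ mirror symmetry: elliptic curves}, arXiv:1612.04623.

\bibitem[KKMS]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[Lur]{Lur} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[McL]{McL} M. McLean, \emph{Floer cohomology, multiplicity and the log canonical threshold}, Geom. Topol. 23 (2019).

\bibitem[Nee]{Nee} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

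\bibitem[Per]{Per} A. Perry, \emph{Noncommutative homological projective duality}, Adv. Math. 350 (2019).

\bibitem[Pom]{Pom} D. Pomerleano, \emph{Intrinsic mirror symmetry and categorical crepant resolutions}, arXiv:2103.01200.

\bibitem[SZ]{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992).

\bibitem[Sei1]{Sei1} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

\bibitem[Sei2]{Sei2} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem[Var]{Var} U. Varolgunes, \emph{Mayer-Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).

\bibitem[WW]{WW} K. Wehrheim and C. Woodward, \emph{Exact triangle for fibered Dehn twists}, arXiv:1503.07614.

\end{thebibliography}
\end{document}
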